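\documentclass[11pt]{amsart}
\usepackage{amssymb,geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\def\H{\mathbb{H}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\Z{\mathbb{Z}}
\def\G{\Gamma}\def\DD{\mathcal{D}}\def\e{\varepsilon}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\intr}{int}

\begin{document}

\title[A J\o rgensen--Thurston Theorem for Hausdorff Dimension]
{A J\o rgensen--Thurston Theorem for the Hausdorff Dimension of Limit Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

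\begin{abstract}
Canary, Minsky and Taylor associated to a compact $3$-manifold $M$ the infimum
$D(M)$ of the Hausdorff dimensions of the limit sets of its hyperbolic
structures. We determine the order structure of the values of this invariant.
For manifolds of bounded negative Euler characteristic they form a closed,
well-ordered subset of $[0,2)$ of order type $\omega^\omega$, and each value is
taken by finitely many acylindrical manifolds. Without the bound the values
are not well-ordered. The main step uses the gap between the critical exponent
of a group and that of a cusp to show that long Dehn fillings strictly lower
the dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the smallest Hausdorff dimension of a limit set
that the topology of a $3$-manifold allows. On the analytic side, we isolate
the contribution of a cusp to the dimension and determine the sign of its
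change under Dehn filling. On the geometric side, we deduce that minimal
dimensions are ordered in the same way as the volumes of hyperbolic
$3$-manifolds.

We first fix some notation. All $3$-manifolds are orientable. A compact
connected $3$-manifold $M$ is \emph{hyperbolizable} if $\intr M$ carries a
complete hyperbolic metric. It is \emph{acylindrical} if $\partial M$ is
incompressible and every properly embedded $\pi_1$-injective annulus is
boundary parallel. For $N=\H^3/\G$ we write $\delta(N)$ for the Hausdorff
dimension of the limit set $L(\G)$.

\begin{defn}[Canary--Minsky--Taylor \cite{CMT}]
The \emph{minimal dimension} of a hyperbolizable manifold $M$ is
\[
D(M)=\inf\{\delta(N):\ N\text{ is complete, hyperbolic and homeomorphic to }\intr M\}.
\]
For an integer $c\ge1$ we put
$\DD_c=\{D(M):\ M\text{ hyperbolizable},\ -c\le\chi(M)<0\}$.
\end{defn}

Nothing is lost by assuming $\chi(M)<0$, since $D(M)\in\{0,2\}$ when
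$\chi(M)=0$.

We recall the background. J\o rgensen and Thurston \cite{Th} proved that the
volumes of finite volume hyperbolic $3$-manifolds form a closed, well-ordered
set of order type $\omega^\omega$, and that volume is finite-to-one. Canary,
Minsky and Taylor proposed $D$ as a topological invariant for the infinite
volume case and compared it with the Gromov norm. They characterized the
manifolds with $D(M)=1$. In \cite[\S7]{CMT} they took up the problem of how the
values are distributed, and showed that they accumulate at $2$, even for
bounded Euler characteristic. For the minimal volume of the convex core,
Storm \cite{St} reduced the corresponding problem to the Gromov norm of the
double. No such formula is available for $D$. Recent work of
Douba--Sambarino--Vargas Pallete \cite{DSV} concerns local minimality of the
dimension and its infimum over all acylindrical manifolds. To our knowledge, it
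has remained open whether the J\o rgensen--Thurston theorem holds for $D$. Our
main results settle this.

\begin{thm*}[Theorem \ref{thm:main}, Theorem \ref{thm:finite}]
Let $c\ge1$. Then
\begin{enumerate}
\item $\DD_c$ is a closed, well-ordered subset of $[0,2)$;
\item the order type of $\DD_c$ is $\omega^\omega$; and
\item each number equals $D(M)$ for only finitely many acylindrical
hyperbolizable $M$ with $-c\le\chi(M)<0$, up to homeomorphism.
\end{enumerate}
\end{thm*}

The bound on the Euler characteristic is necessary.

\begin{thm*}[Theorem \ref{thm:sharp}]
There are hyperbolizable manifolds with $D(M_1)>D(M_2)>\cdots$.
\end{thm*}

\begin{rem*}
Acylindricity is necessary in (3): there are infinitely many books of
$I$-bundles with the same Euler characteristic, and they all have $D=1$
\cite{CMT}. Our proofs do not require knowing which hyperbolic structure, if
any, realizes $D(M)$.
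\end{rem*}

The analytic heart of the paper is the following statement.

\begin{thm*}[Theorem \ref{thm:drop}]
Let $N$ be a nonelementary geometrically finite hyperbolic $3$-manifold of
infinite volume. Every sufficiently long Dehn filling of one or more rank two
cusps of $N$ has a hyperbolic structure $N_s$ with $\delta(N_s)<\delta(N)$.
\end{thm*}

Continuity of the dimension and of small eigenvalues under limits of this kind
is known; see Comar--Taylor \cite{CoT}, Canary--Taylor \cite{CT}, McMullen
\cite{Mc2} and, in finite volume, Pf\"affle--Weiss \cite{PW}. Well-ordering
depends on knowing the side from which the limit is approached.

The idea comes from Kao's work on Manhattan curves \cite{Kao}. Kao treats a
whole cusp excursion as one letter of a countable alphabet and sums the
resulting parabolic series explicitly. The series diverges at its own exponent,
which places the critical exponent strictly above the phase transition, where
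perturbation theory applies. For a rank two cusp the series is
$\sum_{v\in\Z^2\setminus0}|v|^{-2\delta}$ and the gap is $\delta-1$.
Heuristically, a filling of length $\ell$ changes the tail $|v|>\ell$, of size
$\ell^{-2(\delta-1)}$, and moves the rest of the manifold by $O(\ell^{-2})$.
Since $\delta<2$, the tail should decide the sign. We prove this with the
Laplacian in place of the transfer operator; the parabolic series then becomes
an ordinary differential equation in the cusp.

We record two consequences. The first may be compared with the theorem of
Fujiwara--Sela \cite{FS} on growth rates in a hyperbolic group.

\begin{cor*}[Corollary \ref{cor}]
For each $r$, the minimal dimensions of hyperbolizable manifolds with
$r$-generated fundamental group form a well-ordered set. For each $c$, the
Hausdorff dimensions of the circle packing limit sets of maximally parabolic
Kleinian groups with $\chi\ge-c$ form a well-ordered set of type
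$\omega^\omega$.
\end{cor*}

Section \ref{sec:pre} collects background. Section \ref{sec:fill} treats Dehn
filling. In Section \ref{sec:main} we bound $D$ for manifolds glued along
annuli and prove the main results. Two proofs that adapt standard techniques
are given in the Appendix.

\section{Preliminaries}\label{sec:pre}

\subsection{Hyperbolic 3-Manifolds and Their Cusps}

We use coordinates $(z,y)\in\C\times(0,\infty)$ on $\H^3$. For $N=\H^3/\G$,
let $\Omega$ be the domain of discontinuity, $C(N)$ the convex core, and
$C_1(N)$ its closed $1$-neighborhood. The thin part $N^{<\e}$ consists of the
points lying on an essential loop of length less than $\e$, and $N^{\ge\e}$ is
its complement. We fix $\mu\in(0,1)$ such that $2\mu$ is less than the Margulis
constant.

A \emph{cusp region} of rank two, respectively one, is an open set isometric to
\[
\{y>h\}/\langle z+1,z+\tau\rangle,\qquad\text{respectively}\qquad
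\{(\im z)^2+y^2>h^2\}/\langle z+1\rangle .
\]

\begin{defn}
Let $M$ be compact and let $P\subset\partial M$ be a disjoint union of annuli
and tori. We say that $N$ \emph{realizes} $(M,P)$ if $N$ contains cusp regions
with disjoint closures whose complement is homeomorphic to
$\intr M\cup\intr P$, with the frontiers corresponding to $\intr P$.
\end{defn}

In this case $N\cong\intr M$. A geometrically finite $N$ has disjoint cusp
regions whose complement has compact closure in
$\overline N=(\H^3\cup\Omega)/\G$ \cite{Mar,Bow}. So it realizes a pair, which
we call \emph{the pair of $N$}.

If $s$ is a choice of slopes on some tori of $\partial M$, then $M(s)$ is the
Dehn filling, and $P(s)$ is $P$ without the filled tori. We write $s\to\infty$
when the set of filled tori is fixed and each slope leaves every finite set.
The \emph{normalized length} of a slope on a cusp is its length on a cross
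section scaled to have area one. We use the following theorem only in Section
\ref{sec:main}.

\begin{thm}[Futer--Purcell--Schleimer \cite{FPS}]\label{thm:FPS}
Given $\e\in(0,\mu)$ and $J>1$ there is $\alpha>0$ with the following property.
Let $Z$ be a complete hyperbolic manifold homeomorphic to the interior of a
compact $3$-manifold. Choose slopes on some of its rank two cusps, with
normalized lengths $\ell_j$ satisfying $\sum\ell_j^{-2}<\alpha$. Then the
filled manifold has a complete hyperbolic structure $Y$, and there is a
$J$-bilipschitz embedding $Y^{\ge\e}\to Z$.
\end{thm}

\subsection{The Bottom of the Spectrum}

Let $\Delta\ge0$ be the Laplacian, $Q(f)=\int|\nabla f|^2$, and
$\lambda_0(N)=\inf Q(f)/\|f\|^2$, where $\|\cdot\|$ is the $L^2$ norm.

\begin{thm}[\cite{Su1,Su2,Can,BJ,LP}; see {\cite[\S2]{CMT}}]\label{thm:spec}
Let $N=\H^3/\G$ be nonelementary and homeomorphic to the interior of a compact
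manifold, and let $\delta=\delta(N)$.
\begin{enumerate}
\item $\lambda_0(N)=\delta(2-\delta)$ if $\delta\ge1$, and $\lambda_0(N)=1$
otherwise.
\item $\delta<2$ if and only if $N$ is geometrically finite of infinite volume.
In this case $\delta$ is the critical exponent of $\G$, and the spectrum of
$\Delta$ in $[0,1)$ consists of finitely many eigenvalues of finite
multiplicity.
\end{enumerate}
Moreover, $\lambda_0(\H^3/\G)=1$ when $\G$ is abelian.
\end{thm}

Thus, if $1<\delta<2$, then $\lambda_0(N)$ is a simple isolated eigenvalue. Its
positive eigenfunction of norm one is the \emph{ground state}.

\begin{thm}[{\cite[\S2]{CMT}}]\label{thm:CMT}
Let $M$ be hyperbolizable with $\chi(M)<0$. Then $D(M)=0$ if $M$ is a
handlebody, and $1\le D(M)<2$ otherwise. If $D(M)>1$, then $D(M)=D(M')$ for a
hyperbolizable $M'$ with incompressible boundary and $\chi(M)\le\chi(M')<0$,
namely a component of the incompressible core of $M$.
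\end{thm}

We call an open set \emph{elementary} if each component is isometric to an open
subset of a quotient of $\H^3$ by an abelian group. Cusp regions and tubes
about closed geodesics are elementary. The next lemma is the usual IMS
localization.

\begin{lem}\label{lem:IMS}
Let $\sigma$ be a $1$-Lipschitz function on $N$ such that $\{\sigma>a\}$ is
elementary, and let $T>0$. There are Lipschitz functions $\chi_0,\chi_1\ge0$
with $\chi_0^2+\chi_1^2=1$, with $\chi_0=1$ on $\{\sigma\le a\}$ and $\chi_0=0$
on $\{\sigma\ge a+T\}$, such that
\[
Q(f)\ge Q(\chi_0f)+\|\chi_1f\|^2-3T^{-2}\|f\|^2\qquad\text{for all }f\in H^1(N).
\]
\end{lem}

\begin{proof}
Put $\chi_0=\cos\vartheta$ and $\chi_1=\sin\vartheta$, where $\vartheta$
increases linearly from $0$ to $\pi/2$ as $\sigma$ crosses $[a,a+T]$. Then
$Q(f)=Q(\chi_0f)+Q(\chi_1f)-\int|\nabla\vartheta|^2f^2$, and
$Q(\chi_1f)\ge\|\chi_1f\|^2$ by Theorem \ref{thm:spec}.
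\end{proof}

The following volume bound is essentially due to Canary \cite{Can}.

\begin{lem}\label{lem:vol}
Given $c\ge1$ and $d<2$ there is $V$ with the following property. If $M$ has
incompressible boundary, $-c\le\chi(M)<0$, $N\cong\intr M$ and
$\delta(N)\le d$, then $\vol C_1(N)\le V$, and $\partial M$ contains at most
$V$ tori.
\end{lem}

\begin{proof}
The volume of $C_1(N)\setminus C(N)$ is a fixed linear combination of the area
of $\partial C(N)$ and the length of its bending lamination. The area is at
most $4\pi c$. By incompressibility the length is at most a universal multiple
of $c$ \cite{BC}. The test function $\max\{0,1-d(\cdot,C(N))\}$ gives
\[
\lambda_0(N)\vol C(N)\le\vol\big(C_1(N)\setminus C(N)\big).
\]
Together with Theorem \ref{thm:spec}, this bounds $\vol C_1(N)$. Each torus
gives a rank two component of $N^{<\mu}$, whose boundary meets $C(N)$. The ball
of radius $\mu/2$ about such a point is embedded, and lies in $C_1(N)$ and in
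the corresponding component of $N^{<2\mu}$. These balls are disjoint, so their
number is bounded.
\end{proof}

\section{Dehn Filling of Geometrically Finite Manifolds}\label{sec:fill}

In this section $N=\H^3/\G$ is nonelementary, geometrically finite and of
infinite volume, with metric $g_0$ and pair $(M,P)$. It has $k\ge1$ rank two
cusps. We write their regions as $U_j=(\R^2/\Z^2)\times(t_0,\infty)$, with
coordinates $(x,x',t)$, where $t=\log y$ and $t_0\ge0$.

\subsection{Metrics on the Filled Manifolds}

We need Thurston's Dehn surgery deformation in the following quantitative form;
compare \cite{Th,NZ,BO}. For $w\in\C^k$ put $|w|=\max|w_j|$, and define
$R_j\le\infty$ by $e^{-2R_j}=|w_j|$.

\begin{prop}\label{prop:model}
There are a polydisc $W$ about $0\in\C^k$, holomorphic functions $\tau_j$ on
$W$ with $\im\tau_j>0$, and, for $w\in W$, hyperbolic metrics $g_w$ on the
complement in $N$ of the sets $U_j\cap\{t\ge R_j\}$, such that:
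\begin{enumerate}
\item on $U_j$, with $Z=x+\tau_j(w)x'$,
\begin{equation}\label{eq:metric}
g_w=dt^2+\big|e^{-t}dZ+e^{t}\,\overline{w_j}\,d\overline Z\big|^2;
\end{equation}
\item outside $\bigcup U_j$ we have $|g_w-g_0|_{g_0}\le C|w|$, and $g_w=g_0$ on
the rank one cusp regions.
\end{enumerate}
\end{prop}

The proof is in the Appendix. Let $s$ assign slopes $(p_j,q_j)$ to a nonempty
set of rank two cusps, and consider the equations
\[
w_j=-\frac{\pi^2}{(p_j+q_j\tau_j(w))^2}\ \text{ for filled cusps},\qquad
w_j=0\ \text{ for the others}.
\]
On a smaller closed polydisc the right sides tend to $0$ in $C^1$ as
$s\to\infty$. By the contraction principle there is a solution $w=w(s)$ for
large $s$. It is nonzero and tends to $0$.

In a filled cusp put $\xi=2\pi i/(p_j+q_j\tau_j(w))$, so that $\xi^2=4w_j$. Set
$r=R_j-t$ and $\zeta+i\theta=\xi Z$. Multiplying the expression inside the
absolute value in \eqref{eq:metric} by $\xi/|\xi|$, we find
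\[
g_w=dr^2+\cosh^2r\,d\zeta^2+\sinh^2r\,d\theta^2 .
\]
Along the slope, $\zeta+i\theta$ increases by $2\pi i$. So the completion at
$r=0$ is a smooth tube about a closed geodesic, with meridian $(p_j,q_j)$. We
denote the completed manifold by $N_s$. It is a complete hyperbolic manifold
realizing $(M(s),P(s))$.

\subsection{The Gap at a Cusp and the Drop in Dimension}

The first lemma goes back to Beardon; see also \cite{DOP}. We prove it by the
parabolic summation used in \cite{Kao}.

\begin{lem}\label{lem:gap}
We have $1<\delta(N)<2$.
\end{lem}

\begin{proof}
The upper bound is Theorem \ref{thm:spec}. By ping-pong, $\G$ contains a free
product $\Pi*\langle\gamma\rangle$ with $\Pi\cong\Z^2$ parabolic. Fix
$o\in\H^3$. Summing over the words $p_1\gamma\cdots p_n\gamma$ and using the
triangle inequality, the Poincar\'e series at $b$ is at least
\[
\sum_{n\ge1}\Big(e^{-b\,d(o,\gamma o)}\sum_{p\in\Pi\setminus1}e^{-b\,d(o,po)}\Big)^n .
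\]
Translation by $v$ moves $o$ a distance $2\log|v|+O(1)$. Hence the inner sum
tends to infinity as $b\downarrow1$, and the series diverges for some $b>1$.
\end{proof}

In a cusp, an $L^2$ eigenfunction with eigenvalue $1-\nu^2$ that depends only
on $t$ is a multiple of $e^{(1-\nu)t}$. The next lemma shows that in a tube the
logarithmic derivative is smaller, by a definite amount.

\begin{lem}\label{lem:ode}
Let $u>0$ be an $L^2$ eigenfunction on $N_s$ with eigenvalue $1-\nu^2$, where
$0<\nu<1$. Let $\bar u_j(t)$ be its mean over the torus at height $t$ in $U_j$.
Then, for $t_0\le t<R_j$,
\[
0\le\frac{\bar u_j'(t)}{\bar u_j(t)}\le1-\nu-\nu(1-\nu)|w_j|^{\nu}.
\]
\end{lem}

\begin{proof}
Translations of the torus preserve \eqref{eq:metric}, so $\bar u_j$ is an
eigenfunction. If $w_j=0$, it is a multiple of $e^{(1-\nu)t}$ and we are done.
Otherwise $f(r)=\bar u_j(R_j-r)$ is positive and satisfies
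\[
f''+2\coth(2r)f'+(1-\nu^2)f=0,\qquad f'(0)=0 .
\]
Thus $(\sinh(2r)f')'\le0$, and so $f'\le0$. The function $v=f'/f+1-\nu$ has
$v(0)=1-\nu$ and
\[
v'=-v(v+2\nu)-2(\coth(2r)-1)\frac{f'}{f}\ \ge\ -v(v+2\nu).
\]
As long as $v>0$ this gives $(1/v)'\le1+2\nu/v$, and hence
\[
\frac1{v(r)}+\frac1{2\nu}\le\Big(\frac1{1-\nu}+\frac1{2\nu}\Big)e^{2\nu r}.
\]
So $v$ stays positive and $v(r)\ge\nu(1-\nu)e^{-2\nu r}$. Finally,
$\bar u_j'/\bar u_j=1-\nu-v$ and $e^{-2\nu r}\ge e^{-2\nu R_j}=|w_j|^\nu$.
\end{proof}

\begin{thm}[Drop in Dimension]\label{thm:drop}
As $s\to\infty$ we have $\delta(N_s)\to\delta(N)$. Moreover,
$\delta(N_s)<\delta(N)$ for all large $s$.
\end{thm}

\begin{proof}
Write $\lambda=\lambda_0(N)=1-\nu^2$ and $\lambda_s=\lambda_0(N_s)=1-\nu_s^2$
with $\nu,\nu_s\ge0$. By Lemma \ref{lem:gap}, $0<\nu<1$. We must show that
$\lambda_s\to\lambda$ and that eventually $\lambda_s>\lambda$. Let $\varphi$ be
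the ground state of $N$, and let $\lambda_1\in(\lambda,1]$ be a lower bound for
the rest of the spectrum. Put $\eta=|w(s)|=e^{-2R}$. Let $N(T)$ be $N$ without
the sets $U_j\cap\{t>T\}$.

\smallskip\noindent\textbf{Step 1: convergence.}
For each $T$ we have $g_w\to g_0$ uniformly on $N(T)$. Compactly supported test
functions therefore give $\limsup\lambda_s\le\lambda$.

Fix $T>t_0$ and apply Lemma \ref{lem:IMS} on $N_s$, with $\sigma=t$ in the
$U_j$, $\sigma=t_0$ elsewhere, and $a=T$. Let $f\in H^1(N_s)$ have norm one.
Regard $\chi_0f$ as a function on $N$, and write $\chi_0f=b\varphi+f_1$ with
$f_1\perp\varphi$. Then $b^2+\|f_1\|^2+\|\chi_1f\|^2=1+o(1)$, and so
\begin{equation}\label{eq:gap}
Q(f)\ge\lambda+(\lambda_1-\lambda)\big(\|f_1\|^2+\|\chi_1f\|^2\big)-3T^{-2}-o(1),
\end{equation}
uniformly in $f$. As $T$ is arbitrary, $\lambda_s\to\lambda$.

By Theorem \ref{thm:spec}, $N_s$ has a ground state $u$ for large $s$. Take
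$f=u$ in \eqref{eq:gap}. Since $b\ge0$, we get
$\|u-\varphi\|_{L^2(N(T))}\le C/T+o(1)$. The sets $N(T)$ increase with $T$, so
$u\to\varphi$ in $L^2(N(T))$ for every $T$. Lemma \ref{lem:ode} bounds
$\bar u_j'/\bar u_j$. It follows that $\bar u_j(t_0)\to\bar\varphi_j(t_0)>0$,
and that $\bar u_j'(t_0)$ stays bounded.

\smallskip\noindent\textbf{Step 2: Green's formula.}
On $U_j$ write $\varphi=\bar\varphi_j+\varphi_j^\perp$. The mean
$\bar\varphi_j$ is a multiple of $e^{(1-\nu)t}$. The nonzero Fourier modes of
$\varphi$ are multiples of $yK_\nu(2\pi|m|y)$, with $m$ in the dual lattice.
Hence $\varphi_j^\perp$ and its gradient are $O(\exp(-c_0e^t))$ for some
$c_0>0$.

Let $\kappa(t)$ be a translate of a fixed smooth function, equal to $1$ for
$t\le R/2$ and to $0$ for $t\ge R/2+1$. Define
\[
\psi=\varphi\ \text{ on }N(t_0),\qquad \psi=\kappa\varphi_j^\perp\ \text{ on }U_j .
\]
This function jumps by the constant $\bar\varphi_j(t_0)$ across
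$\partial U_j$. Integrating separately over $N(t_0)$ and the $U_j$, put
\[
B_s=\int\big(\langle\nabla u,\nabla\psi\rangle_{g_w}-\lambda_su\psi\big)\,d\vol_{g_w},
\qquad
B_0=\int\big(\langle\nabla u,\nabla\psi\rangle_{g_0}-\lambda u\psi\big)\,d\vol_{g_0},
\]
and $I=\int u\psi\,d\vol_{g_0}$.

We have $|g_w-g_0|_{g_0}\le C\eta$ on $N(t_0)$. On the support of $\psi$ in
$U_j$ we have $|g_w-g_0|_{g_0}\le C\eta e^{2t}$, which is uniformly small. The
function $u$ is bounded in $H^1$, and $e^{2t}\psi$ and $e^{2t}\nabla\psi$ are
bounded in $L^2(U_j)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:compare}
B_s=B_0-(\lambda_s-\lambda)I+O(\eta).
\end{equation}
By Step 1 and the decay of $\varphi_j^\perp$,
\[
I\to\int_{N(t_0)}\varphi^2+\sum_j\int_{U_j}|\varphi_j^\perp|^2>0 .
\]

Let $A_j$ be the $g_0$-area of $\partial U_j$; its $g_w$-area is
$A_j+O(\eta)$. The unit normal is $\partial_t$ in both metrics. Integrate by
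parts, using the equation for $u$ in $B_s$, and the equations for $\varphi$ and
$\varphi_j^\perp$ in $B_0$. There are no terms at infinity, because the metrics
are complete and the functions lie in $H^1$. The terms containing derivatives
of $\kappa$ are $O(\exp(-c_0e^{R/2}))=O(\eta)$. Evaluating all means at $t_0$,
we obtain
\[
B_s=\sum_jA_j\bar\varphi_j\bar u_j'+O(\eta),\qquad
B_0=\sum_jA_j\bar\varphi_j'\bar u_j+O(\eta).
\]

\smallskip\noindent\textbf{Step 3: the sign.}
Insert these into \eqref{eq:compare}. From $\bar\varphi_j'=(1-\nu)\bar\varphi_j$
and Lemma \ref{lem:ode} we get
\[
(\lambda_s-\lambda)I\ \ge\ \sum_jA_j\bar\varphi_j\bar u_j
\Big(\nu_s-\nu+\nu_s(1-\nu_s)|w_j|^{\nu_s}\Big)-C\eta .
\]
Now $\nu_s-\nu=-(\lambda_s-\lambda)/(\nu_s+\nu)$, and $|w_j|=\eta$ for some
$j$. So there is $c_1>0$ such that, for large $s$,
\[
(\lambda_s-\lambda)\Big(I+\frac1{\nu_s+\nu}\sum_jA_j\bar\varphi_j\bar u_j\Big)
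\ \ge\ c_1\eta^{\nu_s}-C\eta .
\]
The factor in large parentheses is positive. Since $\nu_s\to\nu<1$ and
$\eta\to0$, the right side is eventually positive. Hence $\lambda_s>\lambda$.
\end{proof}

\section{The Minimal Dimension}\label{sec:main}

\subsection{Assemblies and Geometric Limits}

Hyperbolic structures of nearly minimal dimension may break into several pieces
along annuli. We need to be able to put such pieces back together.

\begin{defn}
An \emph{assembly} of pairs $(M^1,P^1),\dots,(M^r,P^r)$ is a connected
orientable manifold obtained from $\bigsqcup M^i$ by attaching solid tori and
thickened tori, called \emph{bindings}. Each annulus of each $P^i$ is glued to
an annulus in the boundary of a binding. The annuli in a binding are disjoint,
are $\pi_1$-injective in it, and lie in one of its boundary components.
\end{defn}

For Fuchsian pieces the next result is the theorem on books of $I$-bundles in
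\cite{CMT}, and we borrow from there the idea of pulling the pieces apart.

\begin{prop}\label{prop:glue}
Let $1\le d<2$. Suppose that $N^i$ is nonelementary, realizes $(M^i,P^i)$, and
has $\delta(N^i)\le d$, for $i=1,\dots,r$. Then every assembly $M$ of these
pairs is hyperbolizable, and $D(M)\le d$.
\end{prop}

\begin{proof}
Let $\widehat M$ be obtained from $M$ by drilling out the cores of the solid
torus bindings. Orient the pieces as subsets of $M$. After shrinking them, we
may assume that all rank one regions have the same parameter $h$. Let $H>h$.

Consider a binding with $m$ annuli. They are parallel, so we can order them
cyclically and orient their cores coherently. In the corresponding cusp regions
use positively oriented coordinates in which the oriented core acts by
$z\mapsto z+1$. Then $\im z$ increases across all the annuli in the same
direction, which we take as the direction of the cyclic order. Delete
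$\{|\im z|>H\}$ from each region. Glue the side $\im z=H$ of each region to the
side $\im z=-H$ of the next by a translation. The $m$ regions now form the
complement of $m$ parallel half-cylinders of Euclidean radius $h$ in
\[
\H^3/\langle z+1,\ z+2mHi\rangle .
\]
This is a thickened torus attached along $m$ annuli. Doing this for all
bindings gives a hyperbolic manifold $Z_H\cong\intr\widehat M$. It is complete,
being a finite union of complete closed subsets.

Put $\sigma=\frac12\log((\im z)^2+y^2)$ on the truncated regions and
$\sigma=\log h$ elsewhere. This function is $1$-Lipschitz. The set
$\{\sigma>\log h\}$ is elementary, and $\{\sigma<\log H\}$ is an open subset of
$\bigsqcup N^i$. By Lemma \ref{lem:IMS} and Theorem \ref{thm:spec},
\[
\lambda_0(Z_H)\ge d(2-d)-3\big(\log(H/h)\big)^{-2}.
\]
If there are no solid torus bindings, let $H\to\infty$ to finish.

The meridian of a solid torus binding is a translation by $p+2mHqi$. Here
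$q\ne0$, because the annuli are $\pi_1$-injective in the binding. So its
normalized length is at least $\sqrt{2H}$. Fix $\e$ and $J$. For large $H$,
Theorem \ref{thm:FPS} gives a hyperbolic manifold $Y\cong\intr M$ and a
$J$-bilipschitz embedding $Y^{\ge\e}\to Z_H$.

Every isometry $\gamma$ of $\H^3$ satisfies
$\sinh\frac12d(p,\gamma p)\le e^{d(p,p')}\sinh\frac12d(p',\gamma p')$. Hence
the distance from $Y^{<2\e}$ to $Y^{\ge\mu}$ is at least a number $T(\e)$ that
tends to infinity as $\e\to0$. Apply Lemma \ref{lem:IMS} with
$\sigma=d(\cdot,Y^{\ge\mu})$ and $a=0$, and transport $\chi_0f$ to $Z_H$. This
gives
\[
\lambda_0(Y)\ge J^{-8}\lambda_0(Z_H)-3T(\e)^{-2}.
\]
Let $H\to\infty$, then $J\to1$ and $\e\to0$. Theorem \ref{thm:spec} yields
$D(M)\le d$.
\end{proof}

Let $\mathcal M_c$ be the class of hyperbolizable manifolds with incompressible
boundary and $-c\le\chi<0$. The next proposition adapts J\o rgensen's
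compactness argument; for related results see Taylor \cite{Tay}. It is proved
in the Appendix.

\begin{prop}\label{prop:limit}
Let $M_n\in\mathcal M_c$ and $N_n\cong\intr M_n$, with $\delta(N_n)\to d<2$.
After passing to a subsequence, there are nonelementary geometrically finite
manifolds $N^1,\dots,N^r$ with pairs $(M^i,P^i)$, and slopes $s^i_n\to\infty$
on a fixed, possibly empty, set of tori of $P^i$, such that:
\begin{enumerate}
\item $\delta(N^i)\le d$ for all $i$;
\item $M_n$ is an assembly of the pairs $(M^i(s^i_n),P^i(s^i_n))$; and
\item each $\pi_1(M^i)$ has nonabelian image in $\pi_1(M_n)$.
\end{enumerate}
\end{prop}

\begin{thm}[Limits Are Approached from Below]\label{thm:compact}
Let $M_n\in\mathcal M_c$ with $D(M_n)\to d<2$. After passing to a subsequence,
there are $M_\infty\in\mathcal M_c$ and slopes $s_n\to\infty$ on a fixed,
possibly empty, set of tori of $\partial M_\infty$ such that
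\[
M_n\cong M_\infty(s_n)\qquad\text{and}\qquad D(M_n)\le D(M_\infty)=d .
\]
\end{thm}

\begin{proof}
By Theorem \ref{thm:CMT}, $d\ge1$. Choose $N_n\cong\intr M_n$ with
$\delta(N_n)\to d$, and apply Proposition \ref{prop:limit}. For large $n$,
Theorem \ref{thm:drop} realizes each pair $(M^i(s^i_n),P^i(s^i_n))$ by a
manifold of dimension at most $\delta(N^i)\le d$. (If nothing is filled, use
$N^i$ itself.) Proposition \ref{prop:glue} gives $D(M_n)\le d$.

Drill out from $M_n$ the cores of the filling solid tori and of the solid torus
bindings. The result is an assembly of the pairs $(M^i,P^i)$ in which all
bindings are thickened tori. Such an assembly is determined by how the annuli
are partitioned, cyclically ordered and oriented. There are finitely many
choices, so along a subsequence it is a fixed manifold $\widehat M$. Pass to a
further subsequence so that each torus of $\partial\widehat M$ is never filled
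in $M_n$, or is filled along a constant slope, or is filled along slopes
tending to infinity.

Let $M_\infty$ be the filling of $\widehat M$ along the constant slopes. Then
$M_n\cong M_\infty(s_n)$ with $s_n\to\infty$. Constant slopes occur only on
bindings, so $M_\infty$ is an assembly of the pairs $(M^i,P^i)$. By Proposition
\ref{prop:glue} it is hyperbolizable, and $D(M_\infty)\le d$. It has the same
Euler characteristic as $M_n$, and a compressing disk for a boundary component
of genus at least two would survive in $M_n$. Hence $M_\infty\in\mathcal M_c$.

Finally, let $N\cong\intr M_\infty$ have $\delta(N)<2$. For large $n$ we have
$D(M_n)\le\delta(N)$, by Theorem \ref{thm:drop}, or trivially if no torus is
filled. Thus $d\le\delta(N)$, and so $d\le D(M_\infty)$.
\end{proof}

\subsection{Maximally Parabolic Manifolds}

We also need examples for which $D$ is known exactly. A nonelementary
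hyperbolic manifold with finitely generated fundamental group has at most
$-3\chi$ rank one cusps. It is \emph{maximally parabolic} if it has exactly
$-3\chi>0$ of them. Equivalently, it is geometrically finite and the boundary
of its convex core is a nonempty union of totally geodesic thrice-punctured
spheres. Its limit set is then a circle packing \cite{KMS}.

\begin{lem}\label{lem:rigid}
If $N$ is maximally parabolic, there is a hyperbolizable $M^+$ with
$\chi(M^+)=\chi(N)$ and $D(M^+)=\delta(N)$.
\end{lem}

\begin{proof}
Let $(M,P)$ be the pair of $N$. Form $M^+$ by attaching a separate thickened
torus to each annulus of $P$. The limit set contains circles, so
$\delta(N)\ge1$, and Proposition \ref{prop:glue} gives $D(M^+)\le\delta(N)$. If
$N$ is Fuchsian, equality follows from Theorem \ref{thm:CMT}. Assume it is not.

Let $N^+\cong\intr M^+$ be hyperbolic, and let $N'$ be its cover with group
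$\pi_1(M)$. The cores of the annuli lie in $\Z^2$ subgroups of $\pi_1(M^+)$, so
they are parabolic in $N'$. Hence $N'$ is maximally parabolic, with the same
parabolic elements as $N$. The pared manifold $(M,P)$ is acylindrical, because
$\partial C(N)$ is totally geodesic. By Johannson's theorem \cite{Jo}, the
pairs of $N$ and $N'$ are homeomorphic. Mostow--Prasad rigidity, applied to the
doubles of the convex cores, shows that $N'$ is isometric to $N$. Thus
$\delta(N^+)\ge\delta(N)$.
\end{proof}

The complement of a closed chain of $m\ge5$ unknotted circles in $S^3$ is
hyperbolic \cite{NR}. Each circle bounds a twice-punctured disk. By Adams
\cite{Ad}, these disks may be taken totally geodesic, and gluing along geodesic
thrice-punctured spheres yields complete metrics. Let $X_m$ be the chain
complement cut along one disk. It has two geodesic boundary components,
$m-3$ rank two cusps, and $\chi=-1$. Attaching funnels to its boundary gives a
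maximally parabolic manifold.

\subsection{Proof of Main Results}

\begin{thm}\label{thm:main}
For each $c\ge1$, the set $\DD_c$ is closed in $[0,2)$ and well-ordered, and
its order type is $\omega^\omega$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:CMT}, $\DD_c\subset\{0\}\cup[1,2)$, and each value greater
than $1$ is taken on $\mathcal M_c$. By Theorem \ref{thm:compact}, the limit
$d<2$ of a sequence of such values belongs to $\DD_c$, and infinitely many
terms are at most $d$. So $\DD_c$ is closed in $[0,2)$ and contains no strictly
decreasing sequence.

Let $\DD_c^{(k)}$ be the $k$-th derived set of $\DD_c$ in $[0,2)$.

\smallskip\noindent\textbf{Claim:} every $d>1$ in $\DD_c^{(k)}$ equals $D(M)$
for some $M\in\mathcal M_c$ with at least $k$ boundary tori.

This is clear for $k=0$. For $k\ge1$, induction gives $d=\lim D(M_n)$, where
the values $D(M_n)$ are distinct and each $M_n\in\mathcal M_c$ has at least
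$k-1$ tori. Apply Theorem \ref{thm:compact}. The $M_n$ are pairwise
non-homeomorphic, so some torus of $M_\infty$ is filled. Hence $M_\infty$ has
at least $k$ tori, which proves the claim.

\smallskip
Fix $d<2$. By the claim and Lemma \ref{lem:vol}, $\DD_c^{(k)}\cap[0,d]$ is
empty for large $k$. So $\DD_c\cap[0,d]$ has order type less than
$\omega^\omega$. Therefore $\DD_c$ has order type at most $\omega^\omega$.

Conversely, let $\mathcal R_k$ be the set of dimensions of maximally parabolic
manifolds with $\chi=-1$ and at least $k$ rank two cusps. The manifolds $X_m$
show that $\mathcal R_k\ne\emptyset$, and $\mathcal R_k\subset\DD_1$ by Lemma
\ref{lem:rigid}. The fillings $N_s$ have the same Euler characteristic and the
same rank one cusp regions as $N$, so they remain maximally parabolic. Filling
one cusp and using Theorem \ref{thm:drop}, we see that each point of
$\mathcal R_k$ is the limit of a strictly increasing sequence in
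$\mathcal R_{k-1}$. Hence $\mathcal R_0\subset\DD_c$ has order type at least
$\omega^k$ for every $k$.
\end{proof}

\begin{thm}\label{thm:finite}
For each $c$ and $d$, only finitely many acylindrical $M\in\mathcal M_c$
satisfy $D(M)=d$.
\end{thm}

\begin{proof}
Suppose that $M_n\in\mathcal M_c$ are acylindrical and pairwise
non-homeomorphic, with $D(M_n)=d$. Then $d<2$. Apply Proposition
\ref{prop:limit} to structures $N_n$ with $\delta(N_n)\to d$.

Each gluing annulus is $\pi_1$-injective in $M_n$, so it is boundary parallel.
The solid torus that it cuts off contains no piece, by Proposition
\ref{prop:limit}(3). So that solid torus is the adjacent binding, and the
binding is just a collar of the annulus. Since $M_n$ is connected, $r=1$ and
$M_n\cong M^1(s^1_n)$. The $M_n$ are distinct, so some cusp is filled. For
large $n$, Theorem \ref{thm:drop} now gives $D(M_n)<\delta(N^1)\le d$, a
contradiction.
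\end{proof}

\begin{thm}\label{thm:sharp}
The set $\bigcup_c\DD_c$ contains a strictly decreasing sequence.
\end{thm}

\begin{proof}
For a manifold $Y$ with totally geodesic boundary, let $\beta(Y)$ be the
infimum of $Q(f)/\|f\|^2$ with no boundary condition. It equals $\lambda_0$ of
the double of $Y$.

Cut a chain complement along the disks of two non-adjacent circles, and attach
funnels to two of the four boundary components. Call the result $A$. Its double
is geometrically finite of infinite volume, so $0<\beta(A)\le1$.

Let $X$ consist of copies of $X_5$ glued end to end. The $1$-neighborhood of
$\partial X$ has volume at most $4\pi\cosh^21$. With enough copies, the
function $\min\{1,d(\cdot,\partial X)\}$ therefore has Rayleigh quotient less
than $\beta(A)$.

Let $Y_n$ be $X$ followed by $n$ copies of $A$, glued end to end. Extending the
above function by zero shows that $\beta(Y_n)<\beta(A)\le1$ for all $n$. The
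double of $Y_n$ is maximally parabolic. In particular, $\beta(Y_{n+1})$ is
attained by a positive function $u$ of norm one. Writing $Y_{n+1}=Y_n\cup A$,
we get
\[
\beta(Y_{n+1})=Q(u)\ge\beta(Y_n)\int_{Y_n}u^2+\beta(A)\int_Au^2>\beta(Y_n).
\]
So the dimensions of the doubles strictly decrease. By Lemma \ref{lem:rigid}
they are values of $D$.
\end{proof}

\begin{cor}\label{cor}
For each $r$, the values of $D$ on hyperbolizable manifolds with $r$-generated
fundamental group are well-ordered. For each $c\ge1$, the dimensions of
maximally parabolic manifolds with $\chi\ge-c$ form a well-ordered set of type
$\omega^\omega$.
\end{cor}

\begin{proof}
If $\chi(M)<0$, then $\chi(M)\ge1-b_1(M)\ge1-r$, so the first assertion follows
from Theorem \ref{thm:main}. The second set contains $\mathcal R_0$, and is
contained in $\DD_c$ by Lemma \ref{lem:rigid}.
\end{proof}

\section{Appendix}

\subsection*{The Proof of Proposition \ref{prop:model}}

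Lift the holonomy of $N$ to $\rho:\G\to\mathrm{SL}_2(\C)$. In each cusp, of
either rank, let $a_i\in\G$ be the element $z\mapsto z+1$. Write
$\rho(a_i)=\pm\exp X_i$ with $X_i$ nilpotent.

We use two known facts. First, $\rho$ is a smooth point of
$\mathrm{Hom}(\G,\mathrm{SL}_2(\C))$, with tangent space the space of cocycles
$Z^1(\G,\mathfrak{sl}_2(\C))$ \cite[Theorem 8.44]{Kap}. Second, let $E$ be the
flat $\mathfrak{sl}_2(\C)$-bundle over $N$ with its canonical metric. By the
Matsushima--Murakami formula, the Laplacian on compactly supported $E$-valued
$1$-forms has a positive lower bound; see \cite{HK,MP}. As $N$ is complete,
every closed $L^2$ $1$-form is therefore $d\sigma$ for an $L^2$ section
$\sigma$.

\begin{lem}\label{lem:trace}
The functions $\rho'\mapsto\tr\rho'(a_i)$ have independent differentials at
$\rho$.
\end{lem}

\begin{proof}
Up to sign, the $i$-th differential sends a cocycle $\mathsf z$ to
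$\tr(\mathsf z(a_i)X_i)$. This is its pairing with the twisted cycle
$a_i\otimes X_i$. So it suffices to show that $\sum c_i[a_i\otimes X_i]=0$ in
$H_1(N;E)$ forces all $c_i=0$.

Let $\beta$ be a bump function of integral one and small support, repeated
periodically in the rank two case, and let $B$ be a primitive of $\beta$. Let
$\kappa(y)$ increase from $0$ to $1$ inside the cusp regions. Define a form
$\vartheta$ by
\[
\vartheta=c_i\,\kappa(y)\,\beta(\im z)\,d(\im z)\otimes X_i
\]
in the $i$-th cusp and by zero elsewhere. Then $d\vartheta$ has compact
support and, up to sign, is Poincar\'e dual to $\sum c_i[a_i\otimes X_i]$.
Hence $d\vartheta=d\alpha$ with $\alpha$ compactly supported. We have
$|X_i|\asymp1/y$ and $|d(\im z)|=y$, and the support of $\vartheta$ has finite
volume. So $\vartheta-\alpha$ is closed and $L^2$, and it equals $d\sigma$ with
$\sigma\in L^2$.

On a high horoball over the $i$-th cusp, $\sigma=c_iB(\im z)X_i+X'$ with $X'$
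constant. Invariance under $a_i$ gives $X'=c'X_i$. In rank two, invariance under
the second generator forces $c_i=0$. In rank one, square integrability as
$\im z\to\pm\infty$ forces $c_iB(\pm\infty)+c'=0$, and again $c_i=0$.
\end{proof}

Put $X(w)=\left(\begin{smallmatrix}0&1\\w&0\end{smallmatrix}\right)$, so that
$\tr\exp X(w)=2\cosh\sqrt w=2+w+O(w^2)$. By Lemma \ref{lem:trace} there is a
holomorphic family $\rho_w$, for $w$ near $0\in\C^k$, with $\rho_0=\rho$ and
$\tr\rho_w(a_i)=\pm2\cosh\sqrt{w_i}$. Here we set $w_i=0$ for the rank one
cusps. Work in the coordinates of the $i$-th cusp. Using a cyclic vector we
find holomorphic matrices $h_i(w)$, with $h_i(0)$ the identity, such that
\[
\rho_w(a_i)=\pm h_i(w)\exp(X(w_i))\,h_i(w)^{-1}.
\]
The centralizer of $X(w_i)$ in $\mathfrak{sl}_2(\C)$ is its span. So the second
generator of a rank two cusp has the same form with exponent
$\tau_j(w)X(w_j)$, where $\tau_j$ is holomorphic.

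On the lift of a rank one region put $F_w=h_i(w)$. On the lift of $U_j$ put
\[
F_w(x,x',t)=h_j(w)\exp\big(ZX(w_j)\big)\cdot(0,e^t),\qquad Z=x+\tau_j(w)x'.
\]
These maps extend $\rho_w$-equivariantly to all lifts, and $F_0$ is the
identity. The Killing field of $ZX(w_j)$ at $(0,y)$ is the horizontal vector
$Z+y^2\overline{w_jZ}$. So $F_w$ pulls the hyperbolic metric back to
\eqref{eq:metric}.

We extend $F_w$ over the remaining compact part of $\overline N$ by the usual
Ehresmann--Thurston patching; compare \cite{Mar}. Regard $\overline{\H^3}$ as
half of $S^3$. The action of $\mathrm{SL}_2(\C)$ extends to $S^3$ and commutes
with the reflection. Families of equivariant maps are sections of the
$S^3$-bundle over $\overline N\times W$ defined by the $\rho_w$. Give this
bundle a smooth fibre metric invariant under the reflection.

Cover $\overline N$ by slightly enlarged cusp regions and finitely many small
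simply connected sets. On the former use the maps above. On each of the latter
use the identity map on one chosen lift. These local sections agree at $w=0$,
and they send $\partial\overline N$ into the sphere $\partial\H^3$. Average them
by the fibrewise center of mass, using a partition of unity that leaves the
original cusp regions untouched. For small $w$ this gives equivariant maps
$F_w$ that are smooth in all variables. By symmetry they send $\Omega$ into
$\partial\H^3$.

In the ball model, $F_w$ is $O(|w|)$-close to the identity in $C^1$ on a
compact set covering the compact part of $\overline N$. Since it preserves the
boundary, $1-|F_w(p)|^2=(1+O(|w|))(1-|p|^2)$ there. So the pullback $g_w$ of
the hyperbolic metric satisfies (2). \qed

\subsection*{The Proof of Proposition \ref{prop:limit}}

Write $N_n=\H^3/\G_n$. By Lemma \ref{lem:vol} we may assume
$\vol C_1(N_n)\le V$. The limit sets $L(\G_n)$ are connected, because
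$\partial M_n$ is incompressible. Every point of $C(N_n)$ starts a geodesic ray
in $C(N_n)$, whose $1$-neighborhood lies in $C_1(N_n)$. So the volume bound
also bounds the injectivity radius on $C(N_n)$ from above.

\smallskip\noindent\textbf{Step 1: a single limit.}
Take base points in $C(N_n)$ with injectivity radius bounded below. Along a
subsequence, $\G_n$ converges geometrically to a discrete torsion-free group
$\G$, and $L(\G_n)$ converges to a connected $\G$-invariant set $L'$. The
convex hulls converge to the hull of $L'$. This hull contains the base point,
so $L'$ is infinite.

We argue as in \cite[Chapter 2]{Mc1}. The injectivity radius of $N=\H^3/\G$ is
bounded on the hull of $L'$. It tends to infinity along any ray ending in the
domain of discontinuity. Hence $L'\subset L(\G)$. So $\G$ is nonelementary, and
$L'=L(\G)$ by minimality. Thus the convex cores converge on compact sets, and
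$\vol C_1(N)\le V$. It follows that $N$ is geometrically finite \cite{Bow}.
Transporting compactly supported test functions gives
$\lambda_0(N)\ge\lim\lambda_0(N_n)$, and so $\delta(N)\le d$.

\smallskip\noindent\textbf{Step 2: all the limits.}
Choose points $x^1_n,\dots,x^r_n\in C(N_n)\cap N_n^{\ge\mu}$ whose mutual
distances tend to infinity, with $r$ maximal over all subsequences. The volume
bound bounds $r$. Also $r\ge1$, since the convex core of a nonelementary
manifold is not contained in its $2\mu$-thin part. Let $N^1,\dots,N^r$ be the
limits at these points.

Choose $\e<\mu$ so small that each $(N^i)^{<2\e}$ consists of cusps, that
$\partial C_1(N^i)$ is transverse to $\partial(N^i)^{<\e}$, and that
\[
K^i=C_1(N^i)\cap(N^i)^{\ge\e},\qquad P^i=K^i\cap\partial(N^i)^{<\e}
\]
form a copy of the pair $(M^i,P^i)$ of $N^i$. All small $\e$ will do, by the
standard form of the cusps of a geometrically finite manifold.

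The sets $K_n=C_1(N_n)\cap N_n^{\ge\e}$ stay within bounded distance of the
points $x^i_n$. Indeed, otherwise Step 1 gives another nonelementary limit,
based at points of $C(N_n)$ far from all the $x^i_n$. Its convex core contains
a $2\mu$-thick point, which contradicts the maximality of $r$.

\smallskip\noindent\textbf{Step 3: the topology.}
Pull $K_n$ back to $\bigsqcup N^i$ by the approximate isometries. It is bounded
by parts of $\partial C_1(N_n)$ and of $\partial N_n^{<\e}$. In $\H^3$ these
are $C^1$ boundaries of convex sets that converge to convex sets with $C^1$
boundary. So they converge in $C^1$ on compact sets. By transversality, for
large $n$,
\[
\big(K_n,\ K_n\cap\partial N_n^{<\e}\big)\cong\bigsqcup_i(K^i,P^i).
\]
The induced representations $\pi_1(M^i)\to\G_n$ converge to the holonomy of
$N^i$. Hence any fixed nontrivial element has nontrivial image for large $n$.
Applied to a commutator, this gives (3). It also shows that the annuli of $P^i$
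are $\pi_1$-injective in $M_n$.

The rest of $C_1(N_n)$ consists of its intersections with the components of
$N_n^{<\e}$. Each of these is the quotient of a convex set by $\Z$ or $\Z^2$.
Truncate the cusps of $N_n$ at a depth, depending on $n$, beyond which
$C_1(N_n)$ is a product. Then $C_1(N_n)$ becomes a copy of $M_n$. Each
intersection becomes a compact irreducible manifold with group $\Z$ or $\Z^2$,
that is, a solid torus or a thickened torus. It meets $K_n$ in one of its
boundary components, along components of the $P^i$.

If it meets $K_n$ along annuli, it is a binding. Otherwise it meets $K_n$ along
a single torus of some $P^i$, and it is either a collar or a Dehn filling of
that torus. Along a subsequence the set of filled tori is constant. The filling
slopes tend to infinity, because any fixed slope is eventually nontrivial in
$\G_n$. This proves (2). \qed

\end{document}
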